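\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\theoremstyle{plain}
\newtheorem*{introsquares}{Theorem \ref{squares}}
\newtheorem*{introundec}{Theorem \ref{undec}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\rank}{rank}

\title{Tiling Polygons by Rectangles: Universality Phenomena}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Dehn determined which rectangles can be tiled by squares, and Kenyon and Prasolov-Skopenkov extended his theorem to special classes of polygons. We treat arbitrary polygons, using the positivity properties of response matrices of circular planar electrical networks. We prove that deciding whether a polygon with algebraic vertices can be tiled by squares is equivalent to Hilbert's tenth problem over $\Q$. We then prove, unconditionally, that no algorithm decides whether a polygon can be tiled by squares and rectangles similar to the $1\times\pi$ rectangle. Both results hold already for histograms. They come from a universality theorem for partially known response matrices.
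\end{abstract}

\tableofcontents

\section{Introduction}

\numberwithin{equation}{section}

The study of tilings by squares begins with Dehn \cite{dehn}, who proved that a rectangle has such a tiling exactly when its sides are commensurable. Brooks-Smith-Stone-Tutte \cite{bsst} explained this by turning a tiling into a planar electrical network. Tilings of a rectangle by rectangles of one given shape were later classified by Freiling-Rinne \cite{fr}, Laczkovich-Szekeres \cite{ls}, and Freiling-Laczkovich-Rinne \cite{flr}. In all of these problems, as in this paper, tilings are finite and tiles may be rescaled freely.

One is thus led to the following problem \cite[Problem 4.1]{ps}: which \textit{polygons} can be tiled by rectangles of given shapes? It has been open even for squares. Kenyon \cite{kenyon} solved that case for L-shaped hexagons. Prasolov-Skopenkov \cite[\S4.1]{ps} showed that a polygon whose horizontal sides have distinct heights can be tiled by squares if and only if a certain linear system is solved by a \textit{response matrix} with rational entries. When the heights are linearly independent over $\Q$, the system determines the matrix, and the criterion is an algorithm. Otherwise, one must search a semialgebraic set for a rational point. Our first theorem says that this search is as hard as it could be.

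\begin{introsquares}
The following decision problems are computably reducible to one another.
\begin{enumerate}
\item[(a)] Can a given polygon with real algebraic vertices be tiled by squares?
\item[(b)] Can a given histogram with real algebraic vertices be tiled by squares?
\item[(c)] Does a given polynomial with integer coefficients have a rational zero?
\end{enumerate}
\end{introsquares}

Problem (c) is Hilbert's tenth problem over $\Q$, about which we prove nothing new. Once a second shape is allowed, however, we obtain an unconditional negative answer to the tiling problem.

\begin{introundec}
Let $c>0$ be transcendental. No algorithm decides whether a given histogram, with vertex coordinates in $\Q[c,\sqrt2,\sqrt3,\sqrt5,\ldots]$, can be tiled by squares and rectangles similar to the $1\times c$ rectangle.
\end{introundec}

Alman-Lian-Tran \cite[\S3]{alt} determine which sets of \textit{circular minors} of a response matrix can be positive while the others vanish. Their idea is that a Grassmann-Pl\"ucker relation among nonnegative minors is a combinatorial rule: if one side vanishes, then so does every term on the other. Following them, we consider vanishing patterns of circular minors, which we use to manufacture equations. Through a similar relation (Lemma \ref{force}), a single prescribed pair of voltages and currents forces a whole family of circular minors to vanish. We combine many of these forced conditions to encode an arbitrary system of quadratic equations (Theorem \ref{universal}). The vanishing patterns alone are tame, by \cite{alt}; together with linear conditions, they turn out to be universal in the spirit of Mn\"ev \cite{mnev}.

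The paper is organized as follows. In \S\ref{prelim}, we recall response matrices and their relation to tilings. In \S\ref{partial}, we prove the universality theorem. In \S\ref{tilings}, we deduce Theorems \ref{squares} and \ref{undec}. Two elementary arguments are deferred to the appendices.

\section{Preliminaries: Response Matrices and Tilings}\label{prelim}

\begin{defn}
A \textbf{network} is a finite graph embedded in a disk, with a positive \textbf{conductance} on each edge, and with \textbf{terminals} $0,1,\ldots,b$ in clockwise order on the boundary. Its \textbf{response matrix} $\Lambda$ sends a vector $y$ of voltages at the terminals to the vector $\iota$ of currents entering the network there.
\end{defn}

The matrix $\Lambda$ is symmetric and positive semidefinite, its row sums are zero, and its entries are rational functions over $\Q$ of the conductances. We write $\Lambda[X,Y]$ for the submatrix with rows $X$ and columns $Y$.

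\begin{defn}
If $i_1,\ldots,i_k,j_k,\ldots,j_1$ are distinct terminals in clockwise order, then $\det(-\Lambda_{i_r j_{r'}})$ is a \textbf{circular minor}. Let $\Omega$ be the set of symmetric matrices with row sums zero and nonnegative circular minors. Let $\Omega^+\subset\Omega$ be the subset on which all circular minors are positive.
\end{defn}

The set $\Omega^+$ is nonempty, and it is open among symmetric matrices with row sums zero.

\begin{theorem}[\cite{cgv,cim}; see also \cite{kw}]\label{cim}
Fix the number of terminals.
\begin{enumerate}
\item[(a)] $\Omega$ is the set of response matrices of networks. A rational matrix in $\Omega$ is the response matrix of a network with rational conductances.
\item[(b)] There is a graph whose conductance assignments correspond bijectively to the response matrices in $\Omega^+$. The conductances are computable rational functions over $\Q$ of the off-diagonal entries of $\Lambda$, regular on $\Omega^+$.
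\end{enumerate}
\end{theorem}

The rationality statements come from the recovery procedure of \cite{cim}, which removes boundary edges and boundary spikes one at a time.

We now turn to tilings. A \textbf{polygon} will be a simple polygon with sides parallel to the axes. Rectangles which tile it are then also parallel to the axes. The \textbf{ratio} of a rectangle is its width divided by its height.

\begin{defn}
Number the horizontal sides of a polygon $0,\ldots,b$ clockwise. Its \textbf{side vector} is $(y,\iota)$, where $y_j$ is the height of side $j$, and $\iota_j$ is its length, taken to be positive if the polygon lies below the side and negative otherwise. A \textbf{chord} is a horizontal segment through the interior joining two vertices. A \textbf{histogram} is a polygon formed by $b$ adjacent bars of distinct heights standing on side $0$.
\end{defn}

Thus $(y,\iota)$ is the side vector of a histogram exactly when $\sum_j\iota_j=0$, the $y_j$ are distinct, and $\iota_j>0$ and $y_j>y_0$ for all $j\ge1$. A histogram has no chords.

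The following correspondence is due to \cite{bsst,kenyon,ps}. We recall its proof in Appendix \ref{appA}.

\begin{proposition}\label{corr}
Let $P$ be a polygon with side vector $(y,\iota)$.
\begin{enumerate}
\item[(a)] If a network has $\Lambda y=\iota$, then $P$ is tiled by rectangles whose ratios are conductances of the network, with at most one tile for each edge.
\item[(b)] Given a tiling of $P$ in which no chord is covered by sides of tiles, there is a network with $\Lambda y=\iota$ whose edges are the tiles and whose conductances are their ratios.
\end{enumerate}
\end{proposition}

\numberwithin{equation}{subsection}

\section{Partially Known Response Matrices}\label{partial}

Suppose that $\Lambda$ is rational and $\Lambda y=\iota$. Expanding $(y,\iota)$ in a $\Q$-basis of $\R$ prescribes $\Lambda$ on a rational subspace. In this section, we study the matrices in $\Omega$ with a prescribed restriction to a subspace.

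\subsection{Quadratic Systems and Forced Vanishing}

Let $V$ be the space of pairs $z=(y,\iota)\in\R^{b+1}\times\R^{b+1}$. It carries a symplectic form and an \textbf{energy},
\[
\omega(z,z')=y\cdot\iota'-y'\cdot\iota,\qquad \mc{E}(z)=y\cdot\iota .
\]
The symbol $\perp$ always refers to $\omega$. For a set $X$ of terminals, let $V_X$ consist of the pairs for which both $y$ and $\iota$ are supported on $X$, so that $V_X^\perp=V_{X^c}$. The graph $C(\Lambda)=\{(y,\Lambda y)\}$ of a symmetric matrix is Lagrangian, and $\mc{E}\ge0$ on it if $\Lambda\in\Omega$. Note that
\begin{equation}\label{kernel}
C(\Lambda)\cap V_X\cong\ker\Lambda[X^c,X].
\end{equation}

\begin{defn}
A \textbf{quadratic system} $\Sigma(\ell)$ in the variables $x=(x_1,\ldots,x_n)$ is a list of equations
\[
x_{i_a}x_{j_a}=\ell_a(1,x_1,\ldots,x_n),\qquad a=1,\ldots,m,
\]
where the $\ell_a$ are linear forms. We write $\ell$ for the vector of all of their coefficients. The \textbf{type} of the system consists of $n$ and the pairs $(i_a,j_a)$.
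\end{defn}

\begin{theorem}\label{universal}
Given a type, one can compute a graph $\Gamma$ in the disk, rational functions $\gamma_e\in\Q(x,\ell)$ which are regular and positive at the origin, a rational $\epsilon\in(0,1]$, and vectors $z_1(\ell),\ldots,z_D(\ell)\in V$ which are affine functions of $\ell$ over $\Q$, such that $\lambda(\ell)=\operatorname{span}(z_1(\ell),\ldots,z_D(\ell))$ has the following properties.
\begin{enumerate}
\item[(a)] Every vector of $\lambda(\ell)$ has $\sum_j\iota_j=0$, and $z_1$ is independent of $\ell$ and is the side vector of a histogram.
\item[(b)] Suppose that $x$ solves $\Sigma(\ell)$, and that all coordinates of $x$ and $\ell$ lie in $[-\epsilon,\epsilon]$. Then the $\gamma_e(x,\ell)$ are positive conductances on $\Gamma$, whose response matrix $\Lambda$ satisfies $\lambda(\ell)\subset C(\Lambda)$.
\item[(c)] There are fixed rational vectors $\kappa_i,\nu_i\in V$, with $\mc{E}(\nu_i)<0$, for which the following holds. If $\Lambda\in\Omega$ and $\lambda(\ell)\subset C(\Lambda)$, then $\Sigma(\ell)$ has a solution $x$ with $\kappa_i+x_i\nu_i\in C(\Lambda)$ for $i=1,\ldots,n$.
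\end{enumerate}
\end{theorem}

\begin{rmk}\label{field}
In (c), we have $\nu_i\notin C(\Lambda)$, because its energy is negative. Hence $x_i$ is determined by a nontrivial linear equation, and it lies in the field generated by the entries of $\Lambda$.
\end{rmk}

The source of nonlinear equations is the next lemma, a form of the sign variation theorem of Gantmacher-Krein \cite{gk}. For $z=(y,\iota)$ supported on an arc $J$ of terminals, number $J$ consecutively, and let $\var(z)$ count the sign changes in the sequence $((-1)^iy_i)$, ignoring zeros.

\begin{lemma}\label{force}
Let $\Lambda\in\Omega$, and let $J$ be a proper arc. If $C(\Lambda)\cap V_J$ contains a nonzero vector $z$ with $\var(z)\ge d-1$, then $\dim (C(\Lambda)\cap V_J)\ge d$.
\end{lemma}

\begin{proof}
With its rows suitably ordered, $-\Lambda[J^c,J]$ has only nonnegative minors, since these are circular minors. Let $K$ consist of a maximal independent set of its rows, so that $Ky=0$. Suppose that $K$ has nullity $e\le d-1$. As $|J|\ge d$, the matrix $K$ is not empty.

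For $0<\eta<1$, the matrix $(\eta^{(i-j)^2})$ has only positive minors, and it tends to the identity as $\eta\to0$. Multiply $K$ on the right by this matrix, and $y$ by its inverse. For small $\eta$, no sign changes are lost. By Cauchy-Binet, we may therefore assume that all maximal minors $\Delta_S$ of $K$ are positive.

Choose $i_0<\cdots<i_e$ such that the numbers $(-1)^{i_r+r}y_{i_r}$ are nonzero and of one sign. Let $S$ be the set of remaining columns. Expanding $\det(Ky,K_S)=0$, where $K_S$ consists of the columns in $S$, gives the Pl\"ucker-type relation
\[
\sum_{r=0}^e(-1)^{i_r+r}\,y_{i_r}\,\Delta_{S\cup\{i_r\}}=0.
\]
All of its terms are nonzero and have the same sign, a contradiction. Now apply (\ref{kernel}).
\end{proof}

\subsection{Networks with Bottlenecks}

We next build a network in which the conditions of Lemma \ref{force} hold on many arcs, and which is otherwise generic. Fix $N\ge1$. Divide the terminals into consecutive arcs $B,A,J_1,\ldots,J_N$, called \textbf{blocks}, with $0\in B$. A block $J$ has $w(J)+d(J)$ terminals, as follows:
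\[
\begin{array}{c|ccc}
J& B & A & J_r\\ \hline
w(J) & 3N & N(3N+3) & 3N+3\\
d(J) & 0 & 3 & 2
\end{array}
\]
We extend $w$ and $d$ additively to unions of blocks.

For each block $J$, take an auxiliary arc $J'$ of $w(J)$ terminals, and a rational matrix
\[
\begin{pmatrix}L_J&-T_J\\-T_J^t&M_J\end{pmatrix}\in\Omega^+
\]
on $J\sqcup J'$. Here $T_J$ has positive entries and rank $w(J)$, and $M_J$ is positive definite. Take also a rational $\Theta\in\Omega^+$ on the union of the arcs $J'$, such that every submatrix with disjoint row and column sets has maximal rank. This holds generically, because the entries above the diagonal are independent coordinates.

Realize these matrices on the graphs of Theorem \ref{cim}(b). Glue each block's network to that of $\Theta$ along $J'$, and make the glued terminals interior vertices. We obtain a connected network, whose graph we call $\Gamma$. Let $L,T,M$ be the block diagonal matrices with blocks $L_J,T_J,M_J$. Eliminating the glued vertices shows that the response matrix is
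\begin{equation}\label{glue}
\Lambda_0=L-TGT^t,\qquad G=(\Theta+M)^{-1}.
\end{equation}
Write $C_0=C(\Lambda_0)$ and $Z(X)=C_0\cap V_X$.

\begin{lemma}\label{ranks}
Let $X$ be a nonempty proper union of blocks. Then
\[
\dim Z(X)=d(X)+\max(0,w(X)-w(X^c)).
\]
If $w(X)\le w(X^c)$, then $Z(X)$ is the direct sum of the $Z(J)$ over the blocks $J\subset X$.
\end{lemma}

\begin{proof}
Each $T_J$ is injective, so $\Lambda_0[X^c,X]$ has the same rank as the corresponding off-diagonal block of $G$. An off-diagonal block of the inverse of a positive definite matrix has the same rank as that block of the matrix itself. As $M$ is block diagonal, the rank is that of a submatrix of $\Theta$, namely $\min(w(X),w(X^c))$. The formula follows from (\ref{kernel}). Every single block has $w(J)\le w(J^c)$, and hence $\dim Z(J)=d(J)$. Comparing dimensions gives the last claim.
\end{proof}

Near $\Lambda_0$, these rank conditions are the only obstruction to realizability.

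\begin{lemma}\label{open}
There are rational functions $\gamma_e(\Lambda)$ over $\Q$, regular and positive at $\Lambda_0$, with the following property. Let $\Lambda$ be symmetric with row sums zero, and sufficiently close to $\Lambda_0$. If $\dim(C(\Lambda)\cap V_J)\ge d(J)$ for every block $J$, then $\Lambda$ is the response matrix of $\Gamma$ with conductances $\gamma_e(\Lambda)$.
\end{lemma}

\begin{proof}
For a matrix $Y$ of full column rank, write $Y^+=(Y^tY)^{-1}Y^t$. By Lemma \ref{ranks}, $\Lambda_0[J,J^c]$ has the same column space as $T_J$. Fix a rational $W_J$ with $-\Lambda_0[J,J^c]W_J=T_J$. We define the following matrices in turn.
\begin{itemize}
\item $\wt T$ is block diagonal, with blocks $\wt T_J=-\Lambda[J,J^c]W_J$.
\item $\wt G$ has off-diagonal blocks $-\wt T_J^+\Lambda[J,K](\wt T_K^+)^t$. Its diagonal blocks are those of $G$, with the diagonal entries adjusted so that $\wt G\wt T^t\one=\one$.
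\item $\wt M$ is $M$, with the diagonal entries adjusted so that $\wt M\one=\wt T^t\one$.
\item $\wt L=\Lambda+\wt T\wt G\wt T^t$, and $\wt\Theta=\wt G^{-1}-\wt M$.
\end{itemize}
We have $T^t\one=M\one=(\Theta+M)\one$, and the entries of this vector are positive. Thus all five matrices are rational functions of $\Lambda$, regular at $\Lambda_0$, where they equal $T,G,M,L,\Theta$.

Under our hypothesis, $\rank\Lambda[J,J^c]\le w(J)=\rank\wt T_J$, so these two matrices have the same column space. Hence $\Lambda[J,K]=-\wt T_J\wt G[J',K']\wt T_K^t$ for $J\ne K$, and $\wt L$ is block diagonal. Moreover, $\wt L\one=\wt T\one$ and $\wt\Theta\one=0$. The matrices
\[
\begin{pmatrix}\wt L_J&-\wt T_J\\-\wt T_J^t&\wt M_J\end{pmatrix}\quad\text{and}\quad\wt\Theta
\]
are therefore symmetric with row sums zero. They lie in $\Omega^+$ by openness. Theorem \ref{cim}(b) gives their conductances as rational functions of $\Lambda$. By (\ref{glue}), the glued network has response matrix $\wt L-\wt T\wt G\wt T^t=\Lambda$.
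\end{proof}

\subsection{Proof of Theorem \ref{universal}}

The plan is to give each block $J_r$ one free parameter, and to let the block $A$ select a plane in an auxiliary space $H$. Positivity of the energy will then force two given linear forms to be proportional on that plane, for each $r$. We first express $\Sigma(\ell)$ by conditions of this kind.

Let $H=\R^{n+1}\times\R^{n+1}$, with elements $h=(p,p')$ and coordinates indexed by $0,\ldots,n$. For $x\in\R^n$, let
\[
R(x)=\{(\alpha(1,x),\beta(1,x)):\alpha,\beta\in\R\}\subset H.
\]
Put $N=3n+m$. Define pairs $(f_r,g_r^\ell)$ of linear forms on $H$, and functions $t_r(x)$, for $r=1,\ldots,N$:
\[
\begin{array}{c|c|c|c}
f_r & g_r^\ell & t_r(x) & \\ \hline
p_0 & p_i & x_i & 1\le i\le n\\
p_0' & p_i' & x_i & 1\le i\le n\\
p_0+p_0' & p_i+p_i' & x_i & 1\le i\le n\\
p_0+p'_{i_a} & p_{j_a}+\ell_a(p') & x_{j_a} & 1\le a\le m
\end{array}
\]
The first row is numbered by $r=i$. In each pair the two forms are linearly independent. The map $g^0=(g_1^0,\ldots,g_N^0):H\to\R^N$ has kernel $R(0)$. Let $\Pi$ be its image.

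\begin{lemma}\label{encode}
If $x$ solves $\Sigma(\ell)$, then $g_r^\ell=t_r(x)f_r$ on $R(x)$ for all $r$. Conversely, suppose that $R\subset H$ has dimension at least $2$, and that $g_r^\ell=t_rf_r$ on $R$ for some real numbers $t_r$. Then $(t_1,\ldots,t_n)$ solves $\Sigma(\ell)$.
\end{lemma}

\begin{proof}
The first claim is a substitution. For the converse, the first two rows show that $(p_0,p_0')$ is injective on $R$, and hence bijective. The third row then shows that the three constants belonging to an index $i$ agree. So $R=R(x)$ for $x=(t_1,\ldots,t_n)$. The last row now reads $\alpha x_{j_a}+\beta\ell_a(1,x)=t_r(\alpha+\beta x_{i_a})$ for all $\alpha,\beta$, which gives $\ell_a(1,x)=x_{i_a}x_{j_a}$.
\end{proof}

Now take the network of the previous subsection, for this value of $N$. All choices below are made over $\Q$. Write $J_*=J_1\cup\cdots\cup J_N$ and $Z_r=Z(J_r)$. Lemma \ref{ranks} gives $\dim Z_r=2$, $\dim Z(A)=3$, and
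\begin{equation}\label{dims}
Z(J_*)=\bigoplus_rZ_r,\qquad Z((A\cup J_r)^c)=\bigoplus_{r'\ne r}Z_{r'},\qquad \dim Z(A^c)=\dim Z(J_*)+3N.
\end{equation}

In a $d$-dimensional space of voltages, some $d$ coordinates can be prescribed freely. So we may choose $\kappa_r^*\in Z_r$ with $\var(\kappa_r^*)\ge1$, and $\kappa_A^*\in Z(A)$ with $\var(\kappa_A^*)\ge2$. Complete $\kappa_r^*$ to a basis $\kappa_r^*,\kappa_r$ of $Z_r$.

Let $u=(\one,0)\in C_0$. Since $\Gamma$ is connected, $\Lambda_0$ maps onto the vectors with sum zero. We may thus choose $v=(y,\iota)\in C_0$ with $\iota_j>0$ for all $j\ge1$, and with the $y_j$ distinct. The minimum of $y$ cannot occur at a terminal where the current is positive. Hence it occurs at $0$, and $v$ is the side vector of a histogram.

\begin{lemma}\label{nu}
There are vectors $\nu_r\in V_{J_r}$ such that:
\begin{enumerate}
\item[(a)] $\nu_r$ is orthogonal to $Z_r$, $u$ and $v$;
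\item[(b)] $\sum_r\alpha_r\nu_r\in C_0+V_A$ if and only if $\alpha\in\Pi$;
\item[(c)] $\mc{E}(\nu_r)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=Z(A^c)=(C_0+V_A)^\perp$, and let $\mathrm{pr}_r$ be the projection to $V_{J_r}$. Put
\[
U_r=Z_r+\R\,\mathrm{pr}_ru+\R\,\mathrm{pr}_rv,\qquad Z^r=\{z\in Z:\mathrm{pr}_rz\in U_r\}.
\]
By (\ref{dims}), $\mathrm{pr}_r$ induces an injection $Z/Z(J_*)\to V_{J_r}/Z_r$. So $Z^r$ contains $Z(J_*)$ with codimension at most $2$, and $\sum_rZ^r$ has codimension at least $3N-2N=N$ in $Z$. We can therefore choose linear forms $\chi_1,\ldots,\chi_N$ on $Z$, vanishing on $\sum_rZ^r$, whose space of linear relations is exactly $\Pi$.

The form $\chi_r$ factors through $Z\to V_{J_r}/U_r$, and $\omega$ is nondegenerate on $V_{J_r}$. Hence some $\nu_r\in V_{J_r}$ is orthogonal to $U_r$ and has $\omega(\nu_r,\cdot)=\chi_r$ on $Z$. This gives (a) and (b).

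We may add to $\nu_r$ any vector of $V_{J_r}$ orthogonal to $U_r+\mathrm{pr}_rZ$, a space of dimension at most $3N+4$. The energy is negative definite on $\{(y,-y)\}\subset V_{J_r}$, which has dimension $3N+5$. So one such vector has negative energy, and adding a large multiple of it gives (c).
\end{proof}

Define $\phi_\ell:H\to V_{J_*}$ by
\[
\phi_\ell(h)=\sum_r\bigl(f_r(h)\kappa_r+g_r^\ell(h)\nu_r\bigr).
\]
By Lemma \ref{nu}(b), $\phi_0(H)\subset C_0+V_A$, while $\phi_0(R(0))\subset C_0$. We may thus choose a linear map $\psi:H\to V_A$ such that
\begin{equation}\label{psi}
\psi(h)+\phi_0(h)\in C_0\ \text{ for all }h,\qquad Z(A)=\R\kappa_A^*\oplus\psi(R(0)).
\end{equation}
Finally, set
\[
F_r=Z_r\oplus\R\nu_r,\qquad F_*=\bigoplus_rF_r,\qquad F_A=\R\kappa_A^*+\psi(H),\qquad F=F_A\oplus F_*.
\]

\begin{lemma}\label{F}
We have the following.
\begin{enumerate}
\item[(a)] $F$ is isotropic, and it is orthogonal to $u$ and $v$.
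\item[(b)] $\psi$ is injective, $\kappa_A^*\notin\psi(H)$, and $C_0\cap F=Z(J_*)\oplus\R\kappa_A^*\oplus(\psi+\phi_0)(H)$.
\item[(c)] $(C_0+F)\cap V_{J_r}=F_r$ and $(C_0+F)\cap V_A=F_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{nu}(a), $F_*$ is isotropic and orthogonal to $u$ and $v$. By (\ref{psi}), each $z\in F_A$ has $z+z_*\in C_0$ for some $z_*\in F_*$. As the supports are disjoint, $\omega(z,z')=\omega(z+z_*,z'+z_*')-\omega(z_*,z'_*)=0$ for $z,z'\in F_A$. Also $C_0+F=C_0+F_*$. This proves (a).

If $\psi(h)\in\R\kappa_A^*$, then $\phi_0(h)\in Z(J_*)$. By (\ref{dims}), we get $g^0(h)=0$. So $h\in R(0)$, and $h=0$ by (\ref{psi}). Next, take any element of $C_0\cap F$. Subtracting a vector of $\R\kappa_A^*+(\psi+\phi_0)(H)$ leaves an element of $C_0\cap F_*=Z(J_*)$. This proves (b).

For (c), let $z\in C_0+F_*$. If $z\in V_{J_r}$, then $z$ differs from an element of $F_*$ by a vector of $Z(J_*)\subset F_*$, so $z\in F_r$. If $z\in V_A$, write $z+\sum_r\alpha_r\nu_r\in C_0$. By Lemma \ref{nu}(b), $\alpha=g^0(h)$ for some $h$. Then $z-\psi(h)\in Z(A)\subset F_A$.
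\end{proof}

The vectors $u$ and $v$ are independent modulo $F$, since $F$ vanishes on $B$. So we may choose a complement $\lambda_1$ to $C_0\cap F$ in $C_0\cap F^\perp$ which contains them. Define
\[
\lambda(\ell)=\lambda_1+\R\kappa_A^*+\sum_r\R\kappa_r^*+(\psi+\phi_\ell)(H).
\]
Let $z_1(\ell),\ldots,z_D(\ell)$ consist of a basis of $\lambda_1$ beginning with $v$, the vectors $\kappa_A^*$ and $\kappa_r^*$, and the images of the standard basis of $H$.

\begin{proof}[Proof of Theorem \ref{universal}]
(a) The space $\lambda(\ell)$ lies in the isotropic space $\lambda_1+F$, and it contains $u$. Orthogonality to $u$ means that the currents sum to zero.

(b) Consider the vectors $z_1(\ell),\ldots,z_D(\ell)$, together with the $N$ vectors $\kappa_r+t_r(x)\nu_r$. They lie in $\lambda_1+F$. At $(x,\ell)=(0,0)$ they form a basis of $C_0\cap F^\perp$, by Lemma \ref{F}(b). Let $Y$ and $I$ be the matrices whose columns are their voltage and current parts. Then $Y^tI$ is symmetric, and $Y$ has full column rank near the origin. Put $E=I-\Lambda_0Y$, and
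\[
\Lambda(x,\ell)=\Lambda_0+EY^++(EY^+)^t-(Y^+)^tY^tEY^+.
\]
Since $Y^tE$ is symmetric, this matrix is symmetric and satisfies $\Lambda(x,\ell)Y=I$. Its graph $C$ thus contains all of our vectors. In particular $u\in C$, so the row sums are zero. The matrix is a rational function of $(x,\ell)$, regular at the origin, where it equals $\Lambda_0$. Define $\gamma_e(x,\ell)=\gamma_e(\Lambda(x,\ell))$, using Lemma \ref{open}.

The space $C\cap V_{J_r}$ contains $\kappa_r^*$ and $\kappa_r+t_r(x)\nu_r$. Now suppose that $x$ solves $\Sigma(\ell)$. For $h\in R(x)$, Lemma \ref{encode} gives
\[
\phi_\ell(h)=\sum_rf_r(h)\bigl(\kappa_r+t_r(x)\nu_r\bigr)\in C,
\]
so $\psi(h)\in C$. Together with $\kappa_A^*$, this shows that $\dim(C\cap V_A)\ge3$. Hence Lemma \ref{open} applies when $(x,\ell)$ is small, and (b) holds for all sufficiently small $\epsilon$.

(c) Let $\Lambda\in\Omega$, and suppose that $C=C(\Lambda)$ contains $\lambda(\ell)$. Then $C$ contains $\kappa_r^*$ and $\kappa_A^*$, so Lemma \ref{force} gives
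\begin{equation}\label{forced}
\dim(C\cap V_{J_r})\ge2,\qquad\dim(C\cap V_A)\ge3.
\end{equation}

We claim that $C\cap V_{J_r}\subset F_r$ and $C\cap V_A\subset F_A$. Let $z\in C\cap V_{J_r}$, so that $z\perp\lambda(\ell)$. The projection of $\lambda(\ell)$ to $V_{J_r}$ contains $F_r$, because $f_r$ and $g_r^\ell$ are independent. Thus $z\perp F_r$, and so $z\perp F$. As $z\perp\lambda_1$ as well, $z$ lies in $(C_0\cap F^\perp)^\perp=C_0+F$. Lemma \ref{F}(c) now gives $z\in F_r$. The projection of $\lambda(\ell)$ to $V_A$ contains $F_A$, so the same argument works for $A$.

The energy is nonnegative on $C$. It is negative definite on the span of the $\nu_r$, whose supports are disjoint. So $C$ meets this span trivially, and $\dim(C\cap F_*)\le3N-N=2N$. Comparing with (\ref{forced}), we find real numbers $t_r$ such that
\begin{equation}\label{split}
C\cap F_*=\bigoplus_r\operatorname{span}(\kappa_r^*,\ \kappa_r+t_r\nu_r).
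\end{equation}
By (\ref{forced}) and the claim, $R=\{h\in H:\psi(h)\in C\}$ has dimension at least $2$. For $h\in R$, we have $\psi(h)+\phi_\ell(h)\in\lambda(\ell)\subset C$, and so $\phi_\ell(h)\in C\cap F_*$. By (\ref{split}), this says that $g_r^\ell(h)=t_rf_r(h)$ for all $r$. By Lemma \ref{encode}, $x=(t_1,\ldots,t_n)$ is the required solution.

It remains to check computability. Every choice above is either linear algebra over $\Q$, or a search for a rational point satisfying a decidable condition which is known to hold somewhere. For a given $\epsilon$, statement (b) is a first-order sentence about $\R$. So Tarski's decision procedure finds a suitable $\epsilon$ among $1,\frac12,\frac14,\ldots$.
\end{proof}

\section{Tilings}\label{tilings}

We now turn Diophantine equations into quadratic systems, and quadratic systems into histograms.

\subsection{From Equations to Histograms}

Keep the notation of Theorem \ref{universal}, and let $p_1,p_2,\ldots$ be the primes.

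\begin{defn}
For $\ell$ with all coordinates in $[-1,1]$, let $P(\ell)$ be the histogram with side vector
\[
z_1+\eta\sum_{a=1}^D\sqrt{p_a}\,z_a(\ell).
\]
Here $\eta>0$ is a rational number, so small that this is the side vector of a histogram for all such $\ell$.
\end{defn}

Such an $\eta$ exists and is computable, by Theorem \ref{universal}(a). Let $k$ be $\Q$, or $\Q(c)$ with $c$ transcendental. The numbers $1,\sqrt{p_1},\ldots,\sqrt{p_D}$ are linearly independent over $k$. Hence, if $\ell$ and $\Lambda$ have entries in $k$, then
\begin{equation}\label{generic}
C(\Lambda)\text{ contains the side vector of }P(\ell)\iff\lambda(\ell)\subset C(\Lambda).
\end{equation}

Theorem \ref{universal}(b) only applies to small solutions. We deal with this by a variant of R.~Robinson's reduction to homogeneous equations (see \cite[Chapter 7]{mat}). For a polynomial in $\Q[s]$, let $\|\cdot\|$ be the sum of the absolute values of its coefficients. This norm is submultiplicative. Let $\mc{O}\subset\Q(s)$ be the ring of functions with no pole at $0$ or $\frac12$.

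\begin{lemma}\label{normal}
Let $(\mc{R},\mc{R}')$ be $(\Q,\Q)$ or $(\Q[s],\mc{O})$. Given a system $\mc{F}$ of polynomial equations over $\mc{R}$, one can compute a type, and then for any rational $\epsilon>0$ a quadratic system $\Sigma(\ell)$ of that type, with coefficients in $\mc{R}$ of norm at most $\epsilon$, such that:
\begin{enumerate}
\item[(a)] if $\mc{F}$ has a solution in $\mc{R}$, then $\Sigma(\ell)$ has a solution in $\mc{R}$ with all $\|x_i\|\le\epsilon$;
\item[(b)] if $\Sigma(\ell)$ has a solution in $\mc{R}'$, then so does $\mc{F}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Homogenize $\mc{F}$ with a new variable $\zeta$, and add the equation $\zeta^2+2\theta^2=1$. Rational points are dense on this ellipse, so $\zeta$ may be an arbitrarily small nonzero rational. A solution of $\mc{F}$ in $\mc{R}$ thus gives a solution of the new system with all norms at most $1$. Conversely, $2\theta^2=1$ has no rational solution. So in any solution over $\mc{R}'$, the element $\zeta$ is a unit; for $\mc{O}$, evaluate at $0$ and $\frac12$. Dividing by $\zeta$ solves $\mc{F}$.

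Next, introduce a variable for each nonconstant monomial up to the degree of the system, and define these variables by equations $x_ix_j=x_l$. The equations of the system become linear, say $L(1,x)=0$. We write each of them as $x_\zeta x_\zeta=x_{\zeta^2}+L(1,x)$. This gives a quadratic system, and the small solutions above still have norms at most $1$. Finally, scale all variables by a small rational $\delta$. This replaces $\ell_a(1,x)$ by $\ell_a(\delta^2,\delta x)$, and does not change the type.
\end{proof}

\subsection{Squares}

\begin{theorem}\label{squares}
The following decision problems are computably reducible to one another.
\begin{enumerate}
\item[(a)] Can a given polygon with real algebraic vertices be tiled by squares?
\item[(b)] Can a given histogram with real algebraic vertices be tiled by squares?
\item[(c)] Does a given polynomial with integer coefficients have a rational zero?
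\end{enumerate}
\end{theorem}

\begin{proof}
Problem (b) is a special case of (a). We first reduce (c) to (b). Given a polynomial, compute the type of Lemma \ref{normal}, then the $\epsilon$ of Theorem \ref{universal}, then $\Sigma(\ell)$, and finally $P(\ell)$.

Suppose that the polynomial has a rational zero. Then $\Sigma(\ell)$ has a small rational solution. By Theorem \ref{universal}(b), some network with rational conductances has $\lambda(\ell)\subset C(\Lambda)$. By (\ref{generic}) and Proposition \ref{corr}(a), $P(\ell)$ is tiled by rectangles of rational ratio, and hence by squares.

Conversely, suppose that $P(\ell)$ is tiled by squares. By Proposition \ref{corr}(b) and (\ref{generic}), some rational $\Lambda\in\Omega$ has $\lambda(\ell)\subset C(\Lambda)$. By Theorem \ref{universal}(c) and Remark \ref{field}, $\Sigma(\ell)$ has a rational solution. So the polynomial has a rational zero.

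We now reduce (a) to (c), following the criterion of \cite[\S4.1]{ps}. We claim that $P$ can be tiled by squares if and only if it can be cut along some set of chords into polygons, each of which has $\Lambda y=\iota$ for some rational $\Lambda\in\Omega$. Sufficiency follows from Theorem \ref{cim}(a) and Proposition \ref{corr}(a). For necessity, cut along all chords covered by sides of tiles, and apply Proposition \ref{corr}(b) to each piece.

There are finitely many sets of chords. For each, expand the equations $\Lambda y=\iota$ in a $\Q$-basis of a number field containing the coordinates. Express the nonnegativity of each circular minor by writing it as a sum of four rational squares. Sums of squares and products then combine these conditions into one polynomial equation over $\Q$.
\end{proof}

\begin{rmk}
Apply Theorem \ref{universal} to the equation $x_1x_1=2\delta^2$, with $\delta$ small and rational. The condition $\lambda(\ell)\subset C(\Lambda)$ is then satisfied by a real $\Lambda\in\Omega$, but by no rational one. So, independently of any question of decidability, the rationality requirement in the criterion cannot be dropped after expanding in a $\Q$-basis.
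\end{rmk}

\subsection{Squares and One Further Shape}

Fix a transcendental $c>0$, and put $\sigma=(c-1)/(c+1)\in(-1,1)$. Let $\mc{S}$ be the set of ratios of rectangles which can be tiled by rectangles of ratios $1$, $c$ and $1/c$. We need to know that $\mc{S}$ is large. The following lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{synth}
If $f,g\in\Q[s]$ have $\|f\|,\|g\|<\frac14$, then every positive rational multiple of $\dfrac{1+f(\sigma)}{1+g(\sigma)}$ lies in $\mc{S}$.
\end{lemma}

The undecidable problem that we use is the following.

\begin{theorem}[Denef {\cite{denef}}]\label{denef}
No algorithm decides whether a polynomial in several variables, with coefficients in $\mathbb{Z}[s]$, has a zero in $\Q(s)$.
\end{theorem}

\begin{theorem}\label{undec}
Let $c>0$ be transcendental. No algorithm decides whether a given histogram, with vertex coordinates in $\Q[c,\sqrt2,\sqrt3,\sqrt5,\ldots]$, can be tiled by squares and rectangles similar to the $1\times c$ rectangle.
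\end{theorem}

Here coordinates are given as polynomials over $\Q$ in $c$ and the square roots.

\begin{proof}
Let $\Phi$ be a polynomial over $\mathbb{Z}[s]$, and let $\Phi^h(\xi_0,\xi)$ be its homogenization. Using a standard device for expressing $\xi_0\ne0$, consider the system
\[
\mc{F}:\qquad\Phi^h(\xi_0,\xi)=0,\qquad\xi_0\,\rho=(s\alpha-1)\bigl((2s-1)\beta-1\bigr).
\]
If $\Phi$ has a zero in $\Q(s)$, then $\mc{F}$ has a solution in $\Q[s]$. Indeed, let $\xi_0$ be a common denominator, and factor it as $q_1q_2$ with $q_1(0)\ne0$ and $q_2(\frac12)\ne0$. Take $\alpha$ inverse to $s$ modulo $q_1$, and $\beta$ inverse to $2s-1$ modulo $q_2$. Conversely, in any solution over $\mc{O}$, the two factors on the right are nonzero, as we see by evaluating them at $0$ and $\frac12$ respectively. Then $\xi_0\ne0$, and $\Phi$ has a zero in $\Q(s)$.

Compute the type given by Lemma \ref{normal} for $\mc{F}$, and apply Theorem \ref{universal}. Write
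\[
\gamma_e(x,\ell)=\gamma_e(0,0)\,\frac{1+f_e(x,\ell)}{1+g_e(x,\ell)},
\]
where $f_e$ and $g_e$ are polynomials over $\Q$ vanishing at the origin. Decrease $\epsilon$ so that $f_e$ and $g_e$ have norm less than $\frac14$ whenever their arguments are elements of $\Q[s]$ of norm at most $\epsilon$. Compute $\Sigma(\ell)$ for this $\epsilon$, and let $P=P(\ell(\sigma))$. After scaling by a power of $c+1$, its coordinates have the required form. By Theorem \ref{denef}, it suffices to show that $P$ can be tiled if and only if $\Phi$ has a zero.

Suppose that $\Phi$ has a zero. Then $\Sigma(\ell)$ has a solution $x\in\Q[s]^n$ with all $\|x_i\|\le\epsilon$. As $|\sigma|<1$, Theorem \ref{universal}(b) applies to $(x(\sigma),\ell(\sigma))$. The resulting conductances lie in $\mc{S}$, by Lemma \ref{synth}. By (\ref{generic}) and Proposition \ref{corr}(a), $P$ can be tiled.

Conversely, a tiling of $P$ gives a network with conductances in $\{1,c,1/c\}$. Replace $c$ by $(1+s)/(1-s)$ in this network. We obtain a matrix $\Lambda(s)$ over $\Q(s)$, which is a response matrix for every real $s\in(-1,1)$. By (\ref{generic}), $\lambda(\ell(\sigma))\subset C(\Lambda(\sigma))$. Since $\sigma$ is transcendental, Theorem \ref{universal}(c) and Remark \ref{field} give a solution $x\in\Q(s)^n$ of $\Sigma(\ell)$ such that
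\[
\kappa_i+x_i(s)\nu_i\in C(\Lambda(s))
\]
identically in $s$. Hence $\mc{E}(\kappa_i+x_i(s)\nu_i)\ge0$ for all $s\in(-1,1)$ which are not poles of $x_i$. As $\mc{E}(\nu_i)<0$, this inequality bounds $|x_i(s)|$. So $x_i$ has no poles in $(-1,1)$, and $x\in\mc{O}^n$. By Lemma \ref{normal}(b), $\mc{F}$ has a solution in $\mc{O}$, and therefore $\Phi$ has a zero.
\end{proof}

\begin{corollary}
For the histograms of Theorem \ref{undec} which can be tiled, the least number of tiles is not bounded by any computable function of the input.
\end{corollary}

\begin{proof}
By Proposition \ref{corr}, a tiling with at most $k$ tiles exists exactly when one of finitely many networks, with at most $k$ edges and conductances in $\{1,c,1/c\}$, has $\Lambda y=\iota$. These identities are decidable. A computable bound would thus contradict Theorem \ref{undec}.
\end{proof}

\appendix

\numberwithin{equation}{section}

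\section{Proof of Proposition \ref{corr}}\label{appA}

For (a), extend $y$ to the potential at all vertices, discarding components without terminals. By Kirchhoff's current law, there is a function $X$ on the faces of the network whose increment across each edge, going clockwise around an endpoint, is the current leaving that endpoint through the edge. The values of $X$ on the two boundary faces at terminal $j$ differ by $\iota_j$. After adding a constant, the values on the boundary faces are therefore the abscissas of the vertical sides of $P$.

To an edge $e$, assign the rectangle $R_e$ whose vertical extent is bounded by the potentials of its endpoints, and whose horizontal extent is bounded by the values of $X$ on its two faces. By Ohm's law, $R_e$ is a point or has ratio equal to the conductance of $e$.

Count top sides of rectangles positively and bottom sides negatively. The horizontal sides belonging to a given vertex form a telescoping sum. This sum is zero at an interior vertex, and it is the signed side $j$ of $P$ at terminal $j$. So the compactly supported functions $\sum_e\one_{R_e}$ and $\one_P$ have the same distributional derivative in the vertical direction. They are thus equal almost everywhere, and the nondegenerate $R_e$ tile $P$.

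For (b), take as vertices the connected components of the union of all horizontal sides of tiles. Each tile gives an edge from its top to its bottom, with conductance equal to its ratio. As no chord is covered, the horizontal sides of $P$ lie in distinct components, which we take as terminals. Shrinking the components to points embeds this graph in a disk, with the terminals in the correct order.

Give each vertex its height as potential. The current through a tile is then its width. Along a component, the total width of the tiles below, minus that of the tiles above, is $\iota_j$ at terminal $j$ and zero otherwise. Hence $\Lambda y=\iota$. \qed

\section{Proof of Lemma \ref{synth}}\label{appB}

The set $\mc{S}$ is closed under addition, inversion, and multiplication by positive rationals, since we may juxtapose tilings, rotate them, and arrange copies in a grid. Let
\[
\mc{B}=\Bigl\{\rho\in(-1,1):\frac{1+\rho}{1-\rho}\in\mc{S}\Bigr\}.
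\]
Then $\sigma\in\mc{B}$, and $\mc{B}=-\mc{B}$. The set $\mc{B}$ is also closed under multiplication, by an identity familiar from Bott-Duffin synthesis \cite{bd}: if $\rho,\rho'$ correspond to $a,a'\in\mc{S}$, then
\[
\frac{1+\rho\rho'}{1-\rho\rho'}=\frac{1}{1/a+1/a'}+\frac1{a+a'}\in\mc{S}.
\]
For $\rho\in\mc{B}$, we have $\frac2{1-\rho}=1+\frac{1+\rho}{1-\rho}\in\mc{S}$. So $1-\rho\in\mc{S}$, and likewise $1+\rho\in\mc{S}$. Taking positive rational combinations, we obtain
\begin{equation}\label{convex}
1+\sum_jq_j\rho_j\in\mc{S}\qquad\text{whenever }\rho_j\in\mc{B}\cup\{1\},\ q_j\in\Q,\ \sum_j|q_j|<1.
\end{equation}

Now abbreviate $f(\sigma),g(\sigma)$ to $f,g$. All positive powers of $\sigma$ lie in $\mc{B}$, so (\ref{convex}) gives $1+2g\in\mc{S}$. Equivalently, $\rho=g/(1+g)$ lies in $\mc{B}$. We have
\[
\frac{1+f}{1+g}=1+(f-g)-(f-g)\rho .
\]
The right hand side is $1$ plus a rational combination of the numbers $\sigma^j$ and $\sigma^j\rho$, whose coefficients have total absolute value at most $2\|f-g\|<1$. By (\ref{convex}), it lies in $\mc{S}$. \qed

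\begin{thebibliography}{99}

\bibitem{alt} J. Alman, C. Lian, B. Tran, \textit{Circular planar electrical networks II: positivity phenomena}, arXiv:1309.3011.

\bibitem{bd} R. Bott, R. J. Duffin, \textit{Impedance synthesis without use of transformers}, J. Appl. Phys. 20 (1949), 816.

\bibitem{bsst} R. L. Brooks, C. A. B. Smith, A. H. Stone, W. T. Tutte, \textit{The dissection of rectangles into squares}, Duke Math. J. 7 (1940), 312--340.

\bibitem{cgv} Y. Colin de Verdi\`ere, I. Gitler, D. Vertigan, \textit{R\'eseaux \'electriques planaires II}, Comment. Math. Helv. 71 (1996), 144--167.

\bibitem{cim} E. B. Curtis, D. Ingerman, J. A. Morrow, \textit{Circular planar graphs and resistor networks}, Linear Algebra Appl. 283 (1998), 115--150.

\bibitem{dehn} M. Dehn, \textit{\"Uber Zerlegung von Rechtecken in Rechtecke}, Math. Ann. 57 (1903), 314--332.

\bibitem{denef} J. Denef, \textit{The Diophantine problem for polynomial rings and fields of rational functions}, Trans. Amer. Math. Soc. 242 (1978), 391--399.

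\bibitem{flr} C. Freiling, M. Laczkovich, D. Rinne, \textit{Rectangling a rectangle}, Discrete Comput. Geom. 17 (1997), 217--225.

\bibitem{fr} C. Freiling, D. Rinne, \textit{Tiling a square with similar rectangles}, Math. Res. Lett. 1 (1994), 547--558.

\bibitem{gk} F. R. Gantmacher, M. G. Krein, \textit{Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems}, AMS Chelsea, 2002.

\bibitem{kenyon} R. Kenyon, \textit{Tilings and discrete Dirichlet problems}, Israel J. Math. 105 (1998), 61--84.

\bibitem{kw} R. Kenyon, D. Wilson, \textit{The space of circular planar electrical networks}, arXiv:1411.7425.

\bibitem{ls} M. Laczkovich, G. Szekeres, \textit{Tilings of the square with similar rectangles}, Discrete Comput. Geom. 13 (1995), 569--572.

\bibitem{mat} Yu. Matiyasevich, \textit{Hilbert's Tenth Problem}, MIT Press, 1993.

\bibitem{mnev} N. E. Mn\"ev, \textit{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

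\bibitem{ps} M. Prasolov, M. Skopenkov, \textit{Tiling by rectangles and alternating current}, J. Combin. Theory Ser. A 118 (2011), 920--937.

\end{thebibliography}

\end{document}
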